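# Dispersion for periodic Schrödinger operators on $\mathbb R^d$: logarithmic decay and the generic failure of every power law

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H=-\Delta+V$ on $\mathbb R^d$, with $V$ smooth, real and periodic. We prove that $\|e^{-itH}\|_{L^1\to L^\infty}$ decays at least like a power of $\log t$, with no energy cutoff and no assumption on the band functions. For $d\ge2$ and a rational lattice, we prove that a Baire-generic $V$ admits no power-law decay and no global Strichartz estimate, even for Schwartz data. We also show that the free rate $t^{-d/2}$ holds only for constant $V$.

## 1. Introduction

Let $\Gamma\subset\mathbb R^d$ be a lattice and $\mathcal V$ the Fréchet space of smooth real $\Gamma$-periodic functions. Let $H=-\Delta+V$ with $V\in\mathcal V$. Ammari and Sabri [AS, §1.3] noted that dispersion for $H$ had not been addressed when $d\ge2$. They asked whether the free decay $t^{-d/2}$ persists or slows down.

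**Previous results.** For $d=1$, Cuccagna [Cu] proved $\|e^{-itH}\|_{L^1\to L^\infty}\le Ct^{-1/3}$ for $t\geq1$, following work of Firsova [Fi] and Cai [Ca] on finite-gap potentials. Global Strichartz estimates follow [CV]. There are recent analogues for periodic [DFY] and limit-periodic [BDFY] operators on $\mathbb Z$.

For $d\ge2$, the spectrum is absolutely continuous [Th] and transport is ballistic [AK], but neither fact bounds the kernel of $e^{-itH}$. Potentials that are sums of functions of orthogonal coordinates reduce to $d=1$. Beyond these, I know of no earlier $L^1\to L^\infty$ decay estimate for the full propagator.

**New results.** The first theorem says that dispersion always occurs.

**Theorem A.** *For every $d$, every $\Gamma$ and every $V\in\mathcal V$,*
$$\|e^{-itH}\|_{L^1\to L^\infty}\le C_\alpha(\log t)^{-\alpha}\qquad(t\ge2,\ 0<\alpha<1/d).\tag{1.1}$$
*Moreover, for $t\ge2$ and $0<\epsilon<1$, the kernel of $e^{-itH}$ satisfies*
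$$|K_t(x,y)|\le C_\epsilon\big(t^{-1/2}+\langle (x-y)/t\rangle^{-1}\big)^{1-\epsilon}.\tag{1.2}$$

The one-dimensional theory suggests that (1.1) should improve to a power of $t$, at least generically. It does not. Call $\Gamma$ *rational* if its Gram matrix is a multiple of a rational matrix. The cubic lattices and the planar hexagonal lattice are examples.

**Theorem B.** *Let $d\ge2$ and let $\Gamma$ be rational. For every $V$ in a dense $G_\delta$ subset of $\mathcal V$ there is a Schwartz function $f$ such that*
$$\int_{\mathbb R}|\langle f,e^{-itH}f\rangle|^q\,dt=\infty\qquad\text{for every }1\le q<\infty.$$

For these $V$, Hölder's inequality gives
$$\limsup_{t\to\infty}t^\epsilon\|e^{-itH}\|_{L^1\to L^\infty}=\infty\qquad\text{for every }\epsilon>0.$$
It also shows that every global $L^q_tL^r_x$ estimate with $q<\infty$ fails, whatever loss of derivatives or polynomial weights is allowed. The obstruction occurs at high energies, so it is compatible with the generic nondegeneracy of gap edges [TY].

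**Theorem C.** *For every $d$, every $\Gamma$ and every nonconstant $V\in\mathcal V$, there is $c>0$ such that $\|e^{-itH}\|_{L^1\to L^\infty}\ge c\,t^{-d/2+1/6}$ for $t\ge1$.*

By [Cu], this exponent is attained by potentials depending on one coordinate. Two questions remain open: the exact worst-case rate between Theorems A and B, and Theorem B for irrational lattices.

**Sources of the methods.** Lemma 1 uses resonance geometry of the kind found in [Bou, Pa]. Lemma 2 borrows the elimination of double resonances from Anderson localization [FMSS]. Lemma 4 combines Thomas's complex quasimomentum [Th] with Yomdin's idea of counting near-critical values by algebraic approximation [Yo]. The directional averages in Section 7 appear in [ERT].

**Notation.** Let $\Lambda=\{\theta:\theta\cdot\Gamma\subset2\pi\mathbb Z\}$ and $B_r=\{\theta\in\Lambda:|\theta|\le r\}$. We identify a periodic function $u(x)=\sum u_\theta e^{i\theta\cdot x}$ with $(u_\theta)\in\ell^2(\Lambda)$, so $|u(x)|\le\|u\|_{\ell^1}$. The standard basis is $(e_\theta)$, and $D$ is multiplication by $\theta$. The Bloch operators are
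$$H(\xi)=|\xi+D|^2+V,\qquad\xi\in\mathbb R^d.$$
For $\Omega\subset\Lambda$, $H_\Omega(\xi)$ is the compression to $\ell^2(\Omega)$.

We write $O(r^{-\infty})$ for a quantity that is $O(r^{-N})$ for every $N$. In Sections 2–5, constants never depend on $\xi,\Omega,x,y,t$. Fix a smooth radial nonincreasing cutoff $\chi$, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. Choose the first coordinate axis parallel to a vector of $\Gamma$. Then there is $c_0>0$ with $\theta_1\in c_0\mathbb Z$ for all $\theta\in\Lambda$.

## 2. Localization in frequency

Put $\|u\|_{(s)}=\|\langle D\rangle^su\|$, so that $\|u\|_{\ell^1}\le C\|u\|_{(d)}$. The commutator $[D^\beta,H_\Omega(\xi)]$ is the compression of $[D^\beta,V]$, which has order $|\beta|-1$ and is independent of $\xi$. Duhamel's formula and induction give
$$\|e^{-itH_\Omega(\xi)}u\|_{(s)}\le C_s\langle t\rangle^s\|u\|_{(s)},\qquad s\in\mathbb N.\tag{2.1}$$

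**Lemma 1.** *For $0\in\Omega\subset\Lambda$ and $r\ge1$,*
$$\big\|e^{-itH_\Omega(\xi)}e_0-e^{-itH_{\Omega\cap B_r}(\xi)}e_0\big\|_{\ell^1}=\langle t\rangle^{d+1}O(r^{-\infty}).$$

*Proof.* By (2.1) we may assume that $r$ is large.

*Step 1: a nonresonant annulus.* Define
$$\mathcal M(\ell)=\operatorname{span}\{\eta\in B_{7\ell}:|\eta\cdot\xi|\le\ell^3\}.$$
Choose a basis of $\mathcal M(\ell)$ among these vectors. Nonzero wedge products of lattice vectors have norm bounded below, so the dual basis has norm $O(\ell^{d-1})$. Hence, for large $\ell$, the orthogonal projection of $\xi$ onto $\mathcal M(\ell)$ has length at most $C\ell^{d+2}\le\ell^{d+3}$.

Define $\ell_0<\dots<\ell_{d+1}=r/6$ by $\ell_{j+1}=\ell_j^{d+3}$. The spaces $\mathcal M(\ell_j)$ increase, so two consecutive ones coincide. This gives $\ell\in[r^c,r/6]$, with $c=c(d)>0$, for which the projection of $\xi$ onto $\mathcal M(\ell)$ has length at most $\ell$. We claim that
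$$\big||\xi+\theta|^2-|\xi+\theta'|^2\big|\ge2\ell\quad\text{if }\theta'\in B_\ell,\ \theta\in B_{6\ell},\ |\theta|\ge4\ell.\tag{2.2}$$
The difference equals $2\xi\cdot(\theta-\theta')+|\theta|^2-|\theta'|^2$. If $\theta-\theta'\notin\mathcal M(\ell)$, its modulus is at least $2\ell^3-36\ell^2$. Otherwise it is at least $|\theta|^2-\ell^2-2\ell(|\theta|+\ell)\ge5\ell^2$. This proves (2.2).

*Step 2: eigenvectors do not cross the annulus.* Let $\Omega'=\Omega\cap B_{6\ell}$, and let $\psi$ be a unit eigenvector of $H_{\Omega'}(\xi)$ with eigenvalue $E$. Suppose that $\big||\xi+\theta|^2-E\big|\ge\ell$ for all $\theta\in\Omega'$ within distance $\ell$ of a point $\theta_0$. Let $m_j$ be the $\ell^2$ norm of $\psi$ on $\{|\theta-\theta_0|\le j\ell/N\}$. The eigenvalue equation gives
$$m_j\le\ell^{-1}\Big(\|V\|_{\ell^1}m_{j+1}+\sum_{|\theta|>\ell/N}|V_\theta|\Big),\qquad0\le j<N.$$
Thus $|\psi_{\theta_0}|\le C_N\ell^{-N}$.

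By (2.2), the supposition holds either for $\theta_0=0$, or for all $\theta_0\in\Omega'$ with $|\theta_0|\ge5\ell$. Therefore $|\psi_0\psi_\theta|=O(\ell^{-\infty})$ whenever $|\theta|\ge5\ell$.

*Step 3: comparison.* Expand $u(t)=e^{-itH_{\Omega'}(\xi)}e_0$ in the $O(\ell^d)$ eigenvectors. We get $u_\theta(t)=O(\ell^{-\infty})$ for $|\theta|\ge5\ell$, uniformly in $t$. Since $V$ is smooth, the part of $Vu(t)$ outside $B_{6\ell}$ is $O(\ell^{-\infty})$ in the norm $\|\cdot\|_{(d)}$. By Duhamel's formula and (2.1), both evolutions in the statement differ from $u(t)$ by $\langle t\rangle^{d+1}O(\ell^{-\infty})$. ∎

The next lemma gives localization with no loss in time, after averaging over $\xi$. We write $P_E$ for the spectral projections of a matrix. Sums over $E$ run over distinct eigenvalues.

**Lemma 2.** *Let $\Omega$ be finite, with $0,\theta\in\Omega$, and let $P_E$ refer to $H_\Omega(\xi)$. For every unit ball $U\subset\mathbb R^d$,*
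$$\int_U\sum_E|\langle e_\theta,P_Ee_0\rangle|\,d\xi=O(\langle\theta\rangle^{-\infty}).$$

*Proof.* The integrand is at most $1$, so assume $r=|\theta|/4\ge1$. Let $\Omega_0=\Omega\cap B_r$ and $\Omega_1=\Omega\cap(\theta+B_r)$. Let $\Sigma_i(\xi)$ be the spectrum of $H_{\Omega_i}(\xi)$, and put $\tau=r^{-N}$.

The derivative of $H_{\Omega_i}(\xi)-|\xi|^2$ in the direction $\omega=\theta/|\theta|$ is $2\omega\cdot D$. This is at most $2r$ on $\Omega_0$ and at least $6r$ on $\Omega_1$. By min–max, an ordered eigenvalue for $\Omega_1$ minus one for $\Omega_0$ increases along $\omega$ at rate at least $4r$. Hence $\operatorname{dist}(\Sigma_0,\Sigma_1)>2\tau$ outside a subset of $U$ of measure $Cr^{2d}\tau$.

Choose a smooth $F$ equal to $1$ on $\Sigma_0$ and supported in its open $\tau$-neighbourhood, with $|\hat F(t)|\le Cr^d\tau\langle\tau t\rangle^{-d-3}$. Since $F(H_{\Omega_0})e_0=e_0$, Lemma 1 and Fourier inversion give
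$$\|(1-F(H_\Omega))e_0\|=O(r^{-\infty}).$$
So the spectral component of $e_0$ at distance at least $\tau$ from $\Sigma_0$ has norm $O(r^{-\infty})$. The same holds for $e_\theta$ and $\Sigma_1$, by Lemma 1 applied to $\xi+\theta$ and $\Omega-\theta$.

If $\operatorname{dist}(\Sigma_0,\Sigma_1)>2\tau$, every $E$ is at distance at least $\tau$ from one of the two sets. The integrand is then $O(r^{-\infty})$ by Cauchy–Schwarz. Since $N$ is arbitrary, the lemma follows. ∎

## 3. Oscillatory integrals with a matrix phase

Let $A(\xi)$ be a Hermitian $m\times m$ matrix whose entries are polynomials of degree at most $2$ in $\xi\in\mathbb R^d$. Let $p(\xi,E)$ be the square-free part of $\det(E-A(\xi))$. Its discriminant in $E$ is a nonzero polynomial of degree $O(m^2)$. Call $\xi$ *regular* if this discriminant does not vanish at $\xi$. Almost every $\xi$ is regular.

Near a regular point, the distinct eigenvalues and their projections are analytic, and
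$$\partial_iE=-\frac{\partial_{\xi_i}p}{\partial_Ep},\qquad P_E=\frac{\tilde p(\xi,E)}{\partial_Ep},\qquad P_E(\partial_iA)P_E=(\partial_iE)P_E.\tag{3.1}$$
Here $\tilde p$ is the matrix polynomial of degree $O(m)$ obtained by substituting $Y=A(\xi)$ in $(p(\xi,E)-p(\xi,Y))/(E-Y)$.

**Lemma 3.** *The constants below depend only on $d$.*

*(a) Let $d=1$ and $y\in\mathbb R$. The line can be cut at $O(m^3)$ points so that, on each piece, every ordered eigenvalue $E_j$ is analytic and $E_j'-y$ has constant sign, possibly zero.*

*(b) Let $\varphi\in C_c^1$ be supported in a ball of radius $2L$, with $0\le\varphi\le1$ and total variation at most $4$ on every line. For $a,b\in\mathbb C^m$, $v\in\mathbb R^d$ and $\delta,t>0$,*
$$\Big|\int\varphi\,e^{itv\cdot\xi}\langle a,e^{-itA(\xi)}b\rangle\,d\xi\Big|\le\int\varphi\sum_{|\nabla E-v|_\infty\le\delta}|\langle a,P_Eb\rangle|\,d\xi+\frac{Cm^3L^{d-1}\|a\|\|b\|}{\delta t}.$$

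*Proof.* Restrict to a line that is parallel to a coordinate axis and contains a regular point. It has $O(m^2)$ nonregular points. By Rellich's theorem [Ka, II §6], the distinct eigenvalues extend to at most $m$ analytic branches $E(s)$ on the whole line.

By analyticity, the graph of a branch lies on one irreducible algebraic curve of degree at most $2m$. Bézout's theorem then gives the following fact.

> A real rational function of $(s,E(s))$ of degree $O(m)$ is either constant or takes each value $O(m^2)$ times, at points where its denominator is nonzero.

Applying this to $E'$, using (3.1), proves (a).

For (b), expand in eigenvalues. Assign each pair $(\xi,E)$ with $|\nabla E-v|_\infty>\delta$ to the first index $i$ for which $|\partial_iE-v_i|>\delta$. Consider a branch over a line parallel to the $i$th axis. By the fact above, the points assigned to $i$ form $O(m^2)$ intervals of regular points, up to a finite set. On these intervals,
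$$g=\frac{\langle a,P_Eb\rangle}{\partial_iE-v_i}$$
is bounded by $\|a\|\|b\|/\delta$. The fact also applies to $\operatorname{Re}g$ and $\operatorname{Im}g$. So the total variation of $g$ on these intervals is $O(m^2\|a\|\|b\|/\delta)$.

One integration by parts bounds their contribution by $Cm^2\|a\|\|b\|/(\delta t)$. Sum over the branches and over $i$, and integrate in the other variables. ∎

## 4. Few Bloch waves share a velocity

In this section and the next, fix $0<\beta<1/d$ and $0<\sigma\le1/(20d)$, and put
$$R=(\log t)^\beta,\qquad L=t^\sigma,\qquad\delta=t^{-1/2}.$$

**Lemma 4.** *Let $|v|\le R$. Let $Z$ be the set of regular $\xi$ with $|\xi|\le R$ for which $H_{B_L}(\xi)$ has an eigenvalue $E\le2R^2$ with $|\partial_1E-v_1|\le\delta$. Then $|Z|=O(R^{-\infty})$, uniformly in $v$.*

*Proof.* Let $t$ be large. Fix $\xi'\in\mathbb R^{d-1}$ with $|\xi'|\le R$. Put $A(s)=H_{B_L}(s,\xi')$, extended polynomially to complex $s$. For real $s$, let $E_j(s)$ be its ordered eigenvalues.

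Compare with the eigenvalues for $V=0$, whose square roots are $1$-Lipschitz. If $E_j\le2R^2$ somewhere on $[-R,R]$, then $j\le CR^d$ and $|E_j|\le16R^2$ on all of $[-R,R]$. Fix such a $j$ and put $\phi(s)=E_j(s)-v_1s$. It suffices to show that
$$Z_j=\{s\in[-R,R]:|\phi'(s)|\le\delta\}$$
has measure $O(R^{-\infty})$, uniformly in $j$ and $\xi'$.

Let $\Pi$ project onto $\ell^2(B_{C_1R})$, with $C_1$ a large constant. Consider the complex polydisc $|s|\le12R$, $|E|\le40R^2$. There, the diagonal entries of $A(s)-V-E$ outside $B_{C_1R}$ have modulus at least $|\theta|^2/2$. Hence
$$G(s,E)=\big(\Pi^\perp(A(s)-E)\Pi^\perp\big)^{-1}\Pi^\perp$$
is holomorphic on the polydisc, with norm at most $1$. The Schur complement
$$S(s,E)=\Pi(A(s)-E)\Pi-\Pi VG(s,E)V\Pi$$
has size $O(R^d)$ and satisfies $\|S\|\le CR^2$ and $\|\partial_ES\|\le C$.

*Step 1: level sets.* We show that, uniformly for real $|\mu|\le17R^2$,
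$$\big|\{s\in[-R,R]:|\phi(s)-\mu|\le t^{-1/7}\}\big|=O(R^{-\infty}).\tag{4.1}$$
Put $F(s)=\det S(s,\mu+v_1s)$. On $|s|\le12R$ we have $\log|F|\le B:=CR^d\log R=o(\log t)$.

The matrix $S(s,E_j(s))$ is singular. So on the set in (4.1), $S(s,\mu+v_1s)$ has a singular value $O(t^{-1/7})$. It follows that $|F|\le t^{-1/8}$ on that set.

Choose $a\in[0,c_0]$ with $a-v_1/2\in c_0(\mathbb Z+\frac12)$. Put $b=(1+\|V\|_\infty)/c_0$ and $s_*=a+ib$. The diagonal matrix $A(s_*)-V-\mu-v_1s_*$ has entries with imaginary part $2b(a+\theta_1-v_1/2)$, of modulus at least $1+\|V\|_\infty$. Thus $\|(A(s_*)-\mu-v_1s_*)^{-1}\|\le1$. The inverse of the Schur complement is a compression of this inverse, so $|F(s_*)|\ge1$.

Cartan's estimate [Le, Lecture 11] states the following. Suppose $F$ is holomorphic with $\log|F|\le B$ on $|s-s_*|\le4eR$, and $|F(s_*)|\ge1$. Then, for $0<\kappa<1/2$, we have $\log|F|\ge-CB\log(1/\kappa)$ on $|s-s_*|\le2R$, outside discs of total radius $C\kappa R$.

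Take $\kappa=R^{-N}$. Since $R^d\log^2R=o(\log t)$, the set in (4.1) lies in the exceptional discs. This proves (4.1).

*Step 2: a model of polylogarithmic size.* An eigenvector of $A(s)$ with $|s|\le R$ and eigenvalue $|E|\le16R^2$ satisfies
$$\psi=\Pi\psi-G(s,E)V\Pi\psi.$$
Let $G_{kl}$ be the Taylor coefficients of $G$ at $(0,0)$. Let $X$ be the sum of the ranges of $\Pi$ and of the operators $G_{kl}V\Pi$ with $k+l\le10\log t$. The space $X$ is independent of $s$, and $\dim X\le C(\log t)^3$. By Cauchy's estimates, each such unit eigenvector lies within $t^{-3}$ of $X$.

Let $\tilde E_j(s)$ be the $j$th eigenvalue of the compression of $A(s)$ to $X$. Projection onto $X$ moves unit vectors in the span of the first $j$ eigenvectors by at most $\sqrt j\,t^{-3}$. Since $\|A(s)\|\le t$, min–max gives
$$0\le\tilde E_j(s)-E_j(s)\le t^{-1}\qquad(|s|\le R).$$
Put $\tilde\phi(s)=\tilde E_j(s)-v_1s$.

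*Step 3: counting intervals.* By Lemma 3(a), up to a finite set $Z_j$ is a union of $O(L^{3d})$ intervals on which $\tilde\phi$ is monotone. Comparing the increments of $\phi$ and $\tilde\phi$ on them gives
$$\int_{Z_j}|\tilde\phi'|\le2R\delta+CL^{3d}t^{-1}\le t^{-1/3}.$$
So, apart from a set of measure $t^{-1/6}$, $Z_j$ lies in $\{|s|\le R:|\tilde\phi'|\le t^{-1/6}\}$.

By Lemma 3(a) for the compressed matrix, this last set consists of $O((\log t)^9)$ intervals and points. On each interval, $\phi$ stays within $t^{-1/7}$ of one of its values. Apply (4.1) to each. Since $\log t$ is a fixed power of $R$, we obtain $|Z_j|=O(R^{-\infty})$. ∎

## 5. Proof of Theorem A

Put $v=(x-y)/t$ and $\zeta=\xi-v/2$. For $T\ge1$ define
$$K_t^T(x,y)=(2\pi)^{-d}\int\chi(\xi/T)\,e^{itv\cdot\xi}\,\big(e^{-itH(\xi)}e_0\big)(x)\,d\xi.$$
By the Bloch decomposition, $e^{-itH}f(x)=\int K_t^T(x,y)f(y)\,dy$ whenever $\hat f\in C_c^\infty$ and $T$ is large.

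**Step 1: reduction to a finite matrix.** Split the integral using $\chi(\zeta/L)$ and the dyadic cutoffs $\chi(\zeta/2\rho)-\chi(\zeta/\rho)$, with $\rho=2^kL$ and $k\geq0$.

In a dyadic piece, replace $H(\xi)$ by $H_{B_r}(\xi)$ with $r=\sqrt\rho$. By Lemma 1 the error is $O(\rho^{-\infty})$, since $t\le\rho^{1/\sigma}$. The matrix $H_{B_r}(\xi)-|\xi|^2$ is affine in $\xi$, with derivatives of norm at most $2r$. We include its exponential in the amplitude.

In the variable $z=\zeta/\rho$, the remaining phase is $-t\rho^2|z|^2$ plus a constant, and $1\le|z|\le4$. The amplitude has $N$th derivatives $O(r^{d/2}(t\rho r)^N)$. Each integration by parts therefore gains $r/\rho=\rho^{-1/2}$, and the piece is $O(\rho^{-\infty})$ uniformly in $T$.

Consequently $K_t^T$ converges boundedly as $T\to\infty$, and its limit $K_t$ is the kernel of $e^{-itH}$.

In the central piece, replace $H(\xi)$ by $H_{B_L}(\xi)$, with error $O(t^{-\infty})$. Apply Lemma 3(b) with $m=O(L^d)$, $b=e_0$, and $a$ the vector representing evaluation at $x$, so that $\|a\|=O(L^{d/2})$. We obtain
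$$|K_t(x,y)|\le\int_{\mathbb R^d}\Phi\,d\xi+Ct^{-1/2+5d\sigma},\qquad\Phi(\xi)=\sum_{|\nabla E-v|_\infty\le\delta}|(P_Ee_0)(x)|,\tag{5.1}$$
where $E$ and $P_E$ refer to $H_{B_L}(\xi)$.

**Step 2: localized eigenvectors.** For a parameter $\rho\ge d+1$, put
$$\eta_E=\sum_{|\theta|>\rho}|\theta|\,|(P_Ee_0)_\theta|.$$
By Lemma 2, $\sum_E\eta_E$ has integral $O(\rho^{-\infty})$ over every unit ball.

Let $\mathcal E$ be the set of eigenvalues occurring in $\Phi$ for which $\|P_Ee_0\|>\eta_E$. Put
$$w(\xi)=\Big(\sum_{E\in\mathcal E}\|P_Ee_0\|^2\Big)^{1/2}\le1.$$
Split the Fourier series of $P_Ee_0$ at $|\theta|=\rho$ and use Cauchy–Schwarz. This gives
$$\Phi\le C\rho^{d/2}\Big(w+\sum_E\eta_E\Big).$$

For $E\in\mathcal E$, the unit vector $\psi=P_Ee_0/\|P_Ee_0\|$ satisfies $\||D|\psi\|\le\rho+1$. By (3.1),
$$\nabla E=2\xi+2\langle\psi,D\psi\rangle.\tag{5.2}$$
Hence $w=0$ unless $|\zeta|\le2\rho$. The integral of $\Phi$ over $2\rho<|\zeta|\le4\rho$ is therefore $O(\rho^{-\infty})$. Applying this at the scales $2^k\rho$ and summing, we get
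$$\int\Phi\,d\xi\le C\rho^{d/2}\int_{|\zeta|\le2\rho}w\,d\xi+O(\rho^{-\infty}).\tag{5.3}$$
We will also use
$$\sum_E(E-|\xi|^2)^2\|P_Ee_0\|^2=\|(H_{B_L}(\xi)-|\xi|^2)e_0\|^2\le\|V\|_\infty^2.\tag{5.4}$$

**Step 3: large velocities.** Taking $\rho=d+1$ in (5.3) gives $\int\Phi\le C$. This proves (1.2) for $|v|\le1$.

Let $|v|\ge1$. For $E\in\mathcal E$, (5.2) and $|\zeta|\le2\rho$ give
$$E-|\xi|^2=2\xi\cdot\langle\psi,D\psi\rangle+O(\rho^2)=-v\cdot\zeta+O(\rho^2+\delta|v|).$$
Together with (5.4), this gives $|v\cdot\zeta|\,w\le C(\rho^2+\delta|v|)$.

Put $R_*=\min(|v|,t^{1/2})$ and $\omega=v/|v|$. Since $w\le1$,
$$w\le C\Big(\frac{\rho^2}{R_*|\omega\cdot\zeta|}\Big)^{1-\epsilon}.$$
Take $\rho=(d+1)R_*^\epsilon$ in (5.3). Then $\int\Phi\le CR_*^{-1+(2d+3)\epsilon}$. Since $\epsilon$ and $\sigma$ may be arbitrarily small, (1.2) follows. In particular, $|K_t|\le C_\epsilon R^{-1+\epsilon}$ when $|v|\ge R$.

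**Step 4: small velocities.** Let $|v|\le R$, and take $\rho=R^{1/(2d)}$ with $t$ large. Then $|\zeta|\le2\rho$ implies $|\xi|\le R$. By (5.4), the eigenvalues above $2R^2$ contribute at most $CR^{-2}$ to $w$. Thus $w\le\mathbf 1_Z+CR^{-2}$ almost everywhere.

Lemma 4 and (5.3) give $\int\Phi\le CR^{-1}$. So $|K_t|\le C_\epsilon R^{-1+\epsilon}$ for all $x,y$. Since $R=(\log t)^\beta$ and $\beta<1/d$ is arbitrary, (1.1) follows. ∎

## 6. Proof of Theorem B

After a dilation, we may assume that all inner products in $\Lambda$ are integers. The Schwartz topology is defined by the increasing norms
$$\|f\|_{[j]}=\sum_{|\alpha|\le j}\|\langle\xi\rangle^j\partial^\alpha\hat f\|_2.$$
The main task is to construct wave packets of width about $1/\varrho$ that stay in place for a time of order $\varrho^{-n}$.

**Proposition 5.** *Let $V_0\in\mathcal V$ be a trigonometric polynomial and let $n,r\ge1$ be integers. For each large integer $M$, put $\varrho=M^{-2r-4}$. There are $V_M\in\mathcal V$, $\mu\in\mathbb R$ and a Schwartz function $f$ such that $V_M\to V_0$ in $C^r$ as $M\to\infty$, and*
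$$\|f\|_2=1,\qquad\|f\|_{[j]}\le C_j\varrho^{-2j},\qquad\|(-\Delta+V_M-\mu)f\|_2\le C\varrho^n.$$
*The constants are independent of $M$.*

The idea is to couple the standing wave $\cos(M\gamma_0\cdot x)$ to many plane waves of nearly the same energy. The couplings are chosen to cancel its dispersion to order $2n$.

### 6.1. Choice of frequencies

Subtracting a constant, assume that $V_0$ has mean zero. Let $\mathcal F$ be its finite set of frequencies. Choose nonzero $g,u_0\in\Lambda$ with $g\cdot u_0=0$ and $g\cdot\theta\ne0$ for all $\theta\in\mathcal F$. Choose a prime $p$ dividing none of $|g|^2$, $|u_0|^2$ and $g\cdot\theta$ ($\theta\in\mathcal F$).

The directions of the vectors $u\in u_0+p\Lambda$ are dense. So the reflections
$$g_u=g-2\frac{g\cdot u}{|u|^2}\,u$$
are dense in the sphere of radius $|g|$. For these $u$, the prime $p$ divides $g\cdot u$ but not $|u|^2$.

Let $\mathcal P$ be the space of real even polynomials on $\mathbb R^d$ of degree at most $2n$ that vanish at $0$. The polynomials
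$$\pi_y(z)=\sum_{l=1}^n(y\cdot z)^{2l},\qquad y\in\mathbb R^d,$$
span $\mathcal P$. Indeed, scaling $y$ separates the degrees, and powers of linear forms span each homogeneous component.

Put $J=2\dim\mathcal P$. Choose $y_1,\dots,y_J$ so that:

- each half of the list $\pi_{y_1},\dots,\pi_{y_J}$ is a basis of $\mathcal P$;
- $g,y_1,\dots,y_J$ are pairwise nonparallel.

These conditions define a nonempty open set. We may therefore take each $y_j$ to be a positive multiple of some $g_{u_j}$. Put
$$\nu=\prod_j|u_j|^2,\qquad\gamma_0=\nu g,\qquad\gamma_j=\nu g_{u_j}\in\gamma_0+p\Lambda,$$
$$\Lambda'=\mathbb Z\gamma_0+p\Lambda,\qquad S=\{\gamma\in\Lambda':|\gamma|=|\gamma_0|\}.$$
The set $S$ is finite and symmetric, and contains every $\pm\gamma_j$. If $\gamma\in S$ lies in $m\gamma_0+p\Lambda$, comparing squared lengths gives $m^2\equiv1\pmod p$. Hence $\gamma\cdot\theta\equiv\pm\nu g\cdot\theta\pmod p$, and
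$$\gamma\cdot\theta\ne0\qquad(\gamma\in S,\ \theta\in\mathcal F).\tag{6.1}$$

### 6.2. A finite matrix with a flat eigenvalue

We can write
$$2(\gamma_0\cdot z)^2=\sum_{j=1}^J\beta_j\pi_{y_j}(z)\qquad\text{with all }\beta_j\ne0.\tag{6.2}$$
To see this, note that the coefficients on the first basis are an invertible affine function of those on the second. It suffices to avoid finitely many hyperplanes.

Put $c_{\pm\gamma_j}=2\operatorname{sgn}(\beta_j)|\gamma_j|/|y_j|$ for $j\ge1$, and $c_\gamma=1$ for the other $\gamma\in S\setminus\{\pm\gamma_0\}$. For a small $\eta>0$ and $b\in\mathbb C^J$, define
$$a_{\pm\gamma_0}=-1,\qquad a_\gamma=\eta^2c_\gamma\quad(\gamma\ne\pm\gamma_0),$$
$$W_b(x)=2\cos(2\gamma_0\cdot x)+2\eta^3\sum_{j=1}^Jb_j\cos\big((\gamma_j-\gamma_0)\cdot x\big).$$
Consider the matrix on $\mathbb C^S$ given by
$$\mathcal A(\kappa,b)_{\gamma\gamma'}=(a_\gamma+2\gamma\cdot\kappa)\mathbf 1_{\gamma=\gamma'}+(W_b)_{\gamma-\gamma'}.$$
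For an even analytic function $F$, let $\mathcal JF$ be the sum of its Taylor terms at $0$ of degrees $2,\dots,2n$. A *regular zero* of a map is a zero at which the differential is onto. Regular zeros persist under $C^1$-small perturbations.

**Lemma 6.** *For small $\eta$, there are $b^\circ\in\mathbb R^J$ and a simple eigenvalue $\lambda(\kappa,b)$ of $\mathcal A(\kappa,b)$, holomorphic near $(0,b^\circ)$ and even in $\kappa$, such that the map $b\mapsto\mathcal J\lambda(\cdot,b)\in\mathcal P$ has a regular zero at $b^\circ$.*

*Proof.* Put $\kappa=\eta^2z$, with $z$ in a small fixed complex ball, and let $b$ range over a bounded set.

The frequencies $\pm2\gamma_0$ join only the two points $\pm\gamma_0$ of $S$. So $\mathcal A(\kappa,0)$ consists of a $2\times2$ block and the diagonal entries $\eta^2(c_\gamma+2\gamma\cdot z)$. The block has one eigenvalue near $-2$. The other is
$$\sqrt{1+4\eta^4(\gamma_0\cdot z)^2}-1=2\eta^4(\gamma_0\cdot z)^2+O(\eta^8).$$
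Its projection is within $O(\eta^2)$ of the projection onto $(e_{\gamma_0}+e_{-\gamma_0})/\sqrt2$. A circle $|\lambda|=c\eta^2$ separates it from the rest of the spectrum, and the resolvent is $O(\eta^{-2})$ on that circle.

The perturbation containing $b$ is $O(\eta^3)$. By strict convexity of the sphere, the frequencies $\pm(\gamma_j-\gamma_0)$ join $\gamma_0$ only to $\gamma_j$, and $-\gamma_0$ only to $-\gamma_j$. The first-order correction to the eigenvalue therefore vanishes. The terms of order three and higher total $O(\eta^2(\eta^3/\eta^2)^3)=O(\eta^5)$. Second-order perturbation theory gives
$$
\begin{aligned}
\eta^{-4}\lambda(\eta^2z,b)&=2(\gamma_0\cdot z)^2-\sum_j\sum_\pm\frac{b_j^2/2}{c_{\gamma_j}\pm2\gamma_j\cdot z}+O(\eta)\\
&=2(\gamma_0\cdot z)^2-\sum_j\frac{b_j^2/c_{\gamma_j}}{1-(y_j\cdot z)^2}+O(\eta).
\end{aligned}
$$
This eigenvalue is real for real arguments. It is even in $z$ by the symmetry $\gamma\mapsto-\gamma$.

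Applying $\mathcal J$ to the limit as $\eta\to0$ gives
$$2(\gamma_0\cdot z)^2-\sum_j(b_j^2/c_{\gamma_j})\,\pi_{y_j}.$$
By (6.2), this vanishes at $b_j=\sqrt{\beta_jc_{\gamma_j}}>0$. The zero is regular because the $\pi_{y_j}$ span $\mathcal P$. Uniform convergence of holomorphic functions implies convergence of derivatives, so the regular zero persists for small $\eta$. Undoing the scaling is a linear isomorphism of $\mathcal P$. ∎

Fix such an $\eta$ from now on.

### 6.3. Proof of Proposition 5

For each pair $\pm\gamma\in S$, choose a nonzero $\theta_\gamma=\theta_{-\gamma}\in\Lambda$ that is orthogonal to $\pm\gamma$ and to no other element of $S$. This is possible because $\Lambda\cap\gamma^\perp$ has rank $d-1$. Put $\varepsilon=M^{-r-1}$ and
$$V_M(x)=V_0(x)+2M^{-1/4}\sum_{\gamma\in S/\pm}\tau_\gamma\cos(\theta_\gamma\cdot x)+\varepsilon W_b(Mx).$$
The real parameters $\tau$ and $b$ will stay bounded, so $V_M\to V_0$ in $C^r$. The middle term will compensate for the energy shifts caused by $V_0$.

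**Step 1: a truncation of fixed size.** Make $\Lambda'\times\Lambda$ into a graph with three kinds of steps:

- $(0,\theta)$ with $\theta\in\mathcal F$;
- $(0,\pm\theta_\gamma)$ with $\gamma\in S$;
- $(\pm2\gamma_0,0)$ and $(\pm(\gamma_j-\gamma_0),0)$.

Let $\Omega$ be the set of vertices within graph distance $K=8n(2r+4)$ of $S\times\{0\}$. For large $M$, the map $(\gamma,\theta)\mapsto M\gamma+\theta$ is injective on $\Omega$ together with its neighbours.

Let $\mathcal B(k)$ be the compression of $|k+D|^2+V_M-M^2|\gamma_0|^2$ to the image of $\Omega$. Its size is independent of $M$, and its off-diagonal entries lie on the edges of the graph. At $k=0$ its diagonal entries are
$$M^2(|\gamma|^2-|\gamma_0|^2)+2M\gamma\cdot\theta+|\theta|^2.$$
Call $(\gamma,\theta)$ *slow* if $\gamma\in S$ and $\gamma\cdot\theta=0$. Its diagonal entry is then the integer $|\theta|^2$. All other vertices are *fast*, and their entries have modulus at least $M$. By (6.1), no step from $\mathcal F$ joins two slow vertices.

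**Step 2: tuning the energies.** Let $\mathcal B_0$ be $\mathcal B(0)$ with the term $\varepsilon W_b$ removed. It is block diagonal in $\gamma$. The blocks with $\gamma\notin S$ have only fast vertices, so they have no spectrum in $[-\frac12,\frac12]$.

Consider a block with $\gamma\in S$, and a bounded spectral parameter. Eliminating the fast vertices by a Schur complement changes the slow block by $O(M^{-1})$. The slow block has diagonal $|\theta|^2$, and its only couplings are $M^{-1/4}\tau_\gamma$ along the steps $\pm\theta_\gamma$. So this block has exactly one eigenvalue in $[-\frac12,\frac12]$. Its eigenvector is $e_{(\gamma,0)}+o(1)$, and second-order perturbation theory gives its value:
$$\mu_\gamma(\tau)=-2M^{-1/2}\tau_\gamma^2/|\theta_\gamma|^2+O(M^{-3/4}).$$
This holds uniformly for bounded $\tau$. The function $\mu_\gamma$ is continuous, and $\mu_{-\gamma}=\mu_\gamma$ because the potential is real.

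Put $\mu_*=-2M^{-1/2}$. On the box $0\le\tau_\gamma\le2|\theta_\gamma|$ we have, uniformly,
$$M^{1/2}(\mu_\gamma(\tau)-\mu_*-\varepsilon a_\gamma)\longrightarrow2-2\tau_\gamma^2/|\theta_\gamma|^2.$$
The limit has opposite signs on the faces $\tau_\gamma=0$ and $\tau_\gamma=2|\theta_\gamma|$. By the Poincaré–Miranda theorem we can fix $\tau=\tau(M)$ such that, exactly,
$$\mu_\gamma(\tau)=\mu_*+\varepsilon a_\gamma\qquad\text{for all }\gamma\in S.$$

**Step 3: flattening.** Put $k=\varepsilon\kappa/M=\sqrt\varrho\,\kappa$. For bounded complex $(\kappa,b)$,
$$\mathcal B(k)=\mathcal B_0+\varepsilon\big(2\gamma\cdot\kappa+W_b+O(M^{-1})\big),$$
where $W_b$ acts by convolution in $\gamma$.

Write $\varepsilon^{-1}(\mathcal B(k)-\mu_*)$ in an orthonormal eigenbasis of $\mathcal B_0$. Its block on the $|S|$ eigenvectors from Step 2 is $\mathcal A(\kappa,b)+o(1)$. The off-diagonal blocks are $O(1)$, and the complementary block has inverse $O(\varepsilon)$.

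Its resolvent therefore converges to $(\mathcal A(\kappa,b)-z)^{-1}\oplus0$ on a small circle about $\lambda(0,b^\circ)$. The convergence is uniform in a fixed complex neighbourhood of $(0,b^\circ)$. Taking Riesz projections, we find that $\mathcal B(k)$ has a simple eigenvalue
$$\mu_*+\varepsilon\lambda_M(\kappa,b),\qquad\lambda_M\to\lambda\ \text{uniformly}.$$
The function $\lambda_M$ is holomorphic. There is also a holomorphic eigenvector $\psi(\kappa,b)$ whose norm is bounded above and below uniformly in $M$.

For real arguments, $\lambda_M$ is real. It is even in $\kappa$, because complex conjugation combined with $(\gamma,\theta)\mapsto(-\gamma,-\theta)$ takes $\mathcal B(k)$ to $\mathcal B(-k)$. By Lemma 6 there are real $b_M\to b^\circ$ with $\mathcal J\lambda_M(\cdot,b_M)=0$. Fix $b=b_M$. Cauchy's estimates give
$$|\lambda_M(\kappa,b_M)-\lambda_M(0,b_M)|\le C|\kappa|^{2n}\le C\varrho^n\qquad(|k|\le2\varrho).\tag{6.3}$$

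**Step 4: removing the truncation.** Let $k$ be real with $|k|\le2\varrho$. The eigenvalue of $\mathcal B(k)$ just constructed is $o(1)$. Let $m_i$ be the maximum of $|\psi|$ over the vertices at distance at least $i$ from $S\times\{0\}$. Consider such a vertex, with $2\le i\le K$.

If it is fast, the eigenvalue equation bounds $|\psi|$ there by $CM^{-1}m_{i-1}$.

If it is slow, its diagonal entry is at least $1-o(1)$. Its neighbours through $\mathcal F$ are fast, and its other couplings are $O(M^{-1/4})$. So $|\psi|$ there is at most $CM^{-1}m_{i-2}+CM^{-1/4}m_{i-1}$.

Thus $m_i\le CM^{-1/4}m_{i-2}$, and $m_K\le CM^{-K/8}=C\varrho^n$. Only vertices at distance $K$ have neighbours outside $\Omega$. Extend $\psi$ by zero and put $\mu=M^2|\gamma_0|^2+\mu_*+\varepsilon\lambda_M(0,b_M)$. Together with (6.3), this gives
$$\big\|(|k+D|^2+V_M-\mu)\psi\big\|\le C\varrho^n\qquad(|k|\le2\varrho).\tag{6.4}$$

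**Step 5: the wave packet.** Define $f$ by
$$\hat f(M\gamma+\theta+k)=c\,\varrho^{-d/2}\chi(k/\varrho)\,\psi_{(\gamma,\theta)}(k/\sqrt\varrho,\,b_M)$$
for $(\gamma,\theta)\in\Omega$ and $|k|\le2\varrho$, and let $\hat f=0$ elsewhere. The balls involved are disjoint, so we can choose $c\asymp1$ with $\|f\|_2=1$.

Plancherel's theorem and (6.4) give $\|(-\Delta+V_M-\mu)f\|_2\le C\varrho^n$. The support of $\hat f$ lies in $|\xi|\le CM$, and each derivative costs $O(\varrho^{-1})$. Hence $\|f\|_{[j]}\le C_jM^j\varrho^{-j}\le C_j\varrho^{-2j}$. ∎

### 6.4. The category argument

For $j\ge2$, let $\mathcal G_j$ be the set of $V\in\mathcal V$ for which there are a Schwartz function $f_j$, a number $\mu_j\in\mathbb R$ and $0<h_j<j^{-j}$ with
$$\|f_j\|_2=1,\qquad\|f_j\|_{[j]}\le h_j^{-1/j},\qquad\|(H-\mu_j)f_j\|_2<h_j.$$
This set is open. To see that it is dense, apply Proposition 5 with $n=3j^2+1$ and take $h_j=\varrho^{3j^2}$. Trigonometric polynomials are dense and $r$ is arbitrary, so density follows. Thus $\bigcap_j\mathcal G_j$ is a dense $G_\delta$.

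Fix $V$ in this intersection. Put
$$I_j=[\mu_j-2h_j,\mu_j+2h_j],\qquad T_j=h_j^{-2/j}\mathbf 1_{I_j}(H).$$
By the spectral theorem,
$$\|T_jf_j\|_2\ge\tfrac12h_j^{-2/j}\ge\tfrac j2\|f_j\|_{[j]}.$$
So the maps $T_j$ from Schwartz space to $L^2$ are not equicontinuous. By the Banach–Steinhaus theorem, some Schwartz function $f$ has $\sup_j\|T_jf\|_2=\infty$. Its spectral measure $\nu_f$ satisfies
$$\nu_f(I_j)\ge h_j^{4/j}\qquad\text{for infinitely many }j.\tag{6.5}$$

Suppose that $\langle f,e^{-itH}f\rangle$ belongs to $L^q(\mathbb R)$ for some $1\le q<\infty$. Majorize $\mathbf 1_{I_j}$ by a Fejér kernel and use Hölder's inequality:
$$\nu_f(I_j)\le Ch_j\int_{|t|\le1/h_j}|\langle f,e^{-itH}f\rangle|\,dt\le C_fh_j^{1/q}.$$
Since $h_j\to0$, this contradicts (6.5). ∎

## 7. Proof of Theorem C

**Dimension one.** By Borg's theorem [Bor], a nonconstant periodic potential has a spectral gap. By [Ka, Theorem VII.3.9], the eigenvalues and normalized eigenfunctions of $H(k)$ can be chosen analytic in $k\in\mathbb R$. Take a branch $E(k),\psi_k$ with a value below the gap. It cannot cross the gap, so $E$ is bounded. Hence $E''(k_0)=0$ for some $k_0$.

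Let $\varrho=c_1t^{-1/3}$, with $c_1$ small, and put
$$f(x)=\int\chi\big((k-k_0)/\varrho\big)e^{ikx}\psi_k(x)\,dk.$$
Then $\|f\|_2^2\asymp\varrho$. On the support of the cutoff, the function $t\big(E(k)-E(k_0)-E'(k_0)(k-k_0)\big)$ has $j$th derivative $O(\varrho^{-j})$ for $j\le2$. Two integrations by parts give
$$|f(x)|\le C\varrho\langle\varrho x\rangle^{-2},\qquad|e^{-itH}f(x)|\le C\varrho\langle\varrho(x-tE'(k_0))\rangle^{-2}.$$
So both functions have bounded $L^1$ norm. Therefore
$$\|e^{-itH}f\|_\infty\ge\frac{\|f\|_2^2}{\|e^{-itH}f\|_1}\ge c\,t^{-1/3}\|f\|_1.$$

**Higher dimensions.** Choose $\theta_0\ne0$ with $V_{\theta_0}\ne0$. Choose $\omega\perp\theta_0$ that is not orthogonal to any element of $\Lambda\setminus\mathbb R\theta_0$. The directional average
$$\bar V(x)=\sum_{\theta\in\Lambda\cap\mathbb R\theta_0}V_\theta e^{i\theta\cdot x}$$
is a nonconstant periodic function of one variable.

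Let $U_\lambda(t)$ be the propagator from time $0$ of $-\Delta+V(x+2\lambda t\omega)$. By a Galilean transformation, it has the same $L^1\to L^\infty$ norm as $e^{-itH}$.

Expand $U_\lambda(t)f$ in its Dyson series, and expand each factor $V$ in its Fourier series. The result converges absolutely in $L^2$, uniformly in $\lambda$. In each term, $\lambda$ appears only through a factor $\exp(2i\lambda\sum_js_j\,\omega\cdot\theta_j)$, integrated over a simplex of times $s_j$. By the Riemann–Lebesgue lemma, the term tends to zero as $\lambda\to\infty$ unless every $\theta_j$ lies in $\mathbb R\theta_0$. Hence
$$U_\lambda(t)\to e^{-it(-\Delta+\bar V)}\qquad\text{strongly on }L^2.$$

An $L^1\to L^\infty$ bound passes to strong limits. The limit is the tensor product of a one-dimensional periodic propagator and the free propagator in $d-1$ variables. Testing on product functions gives
$$\|e^{-itH}\|_{L^1\to L^\infty}\ge c\,t^{-1/3}\,t^{-(d-1)/2}=c\,t^{-d/2+1/6}.\qquad∎$$
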